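\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathcal M}
\newcommand{\MGC}{\mathsf{MGC}}
\newcommand{\LGC}{\mathsf{LGC}}
\newcommand{\HGC}{\mathsf{HGC}}
\newcommand{\W}{\mathsf W}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Flows on hairy graphs and moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complexes of hairy graphs that carry an integer flow. We show that one may discard all graphs in which strands of the flow join and later separate. In the remaining graphs the flow runs along directed acyclic pieces and disjoint circles. It follows that the compactly supported cohomology of Outer space is concentrated in the top degree. The weight 0 compactly supported cohomology of $\MM_g$ is then, in every degree, the homology of $\Out(F_g)$ with coefficients in one module of Jacobi diagrams, and similarly with marked points. We conjecture that the $\ell^2$-homology of this module lies in the middle degree. We do not prove the conjecture, but we reduce it to a vanishing statement in odd loop orders.
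\end{abstract}

\maketitle

\section{Introduction}
Two of the three graph complexes of Kontsevich \cite{K} compute the cohomology of groups, namely of $\Out(F_g)$ in the Lie case and of mapping class groups in the associative case. The commutative one computes the weight 0 part of the compactly supported cohomology of the moduli spaces of curves, by the work of Chan, Galatius and Payne \cite{CGP1,CGP2}. Andersson, Willwacher and \v Zivkovi\'c \cite{AWZ} replaced it by a complex of directed acyclic graphs, and so connected it to Lie bialgebras and ribbon graphs, see also \cite{MW,Kal}.

The commutative graph cohomology is now known in its bottom degree \cite{W,WDD,NW}. Its total dimension grows super-exponentially \cite{Bor}, but it is not known in which degrees most of the classes lie. In this paper we identify the commutative graph cohomology with a twisted group homology, and use this description to propose an answer. As in \cite{AWZ} the method is to put directions on the edges. Here they come from a homology class.

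Our main object is the complex $\MGC_{g,S}$ of finite integer linear combinations of \emph{marked} graphs of loop order $g$, with hairs labelled by a finite set $S$. A marking is a homotopy class of homotopy equivalences from a fixed graph $X$, relative to the ends of the hairs. The group $\Pi_{g,S}$ of self-equivalences of $X$ acts on the complex. It is $\Out(F_g)$ if $S$ is empty, and $\Aut(F_g)$ if $|S|=1$. We grade graphs by the \emph{defect} $\sum_v(\mathrm{val}(v)-3)$. The differential $\delta$ splits vertices and lowers the defect by one.

A class $p\in H_1(X,S;\Z)$ defines a flow on every marked graph. We call the graph \emph{laminar} for $p$ if no directed path leads from a vertex where the flow merges to a vertex where it forks. Paths of length zero count. The laminar graphs span a subcomplex $\LGC^p_{g,S}$, and our main technical result is the following.

\begin{thm}\label{thm:main}
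For every $p\in H_1(X,S;\Z)$ the inclusion
\[
\LGC^p_{g,S}\to\MGC_{g,S}
\]
is a quasi-isomorphism over $\Z$.
\end{thm}

Let $J_{g,S}=H_0(\MGC_{g,S})$ be the $\Pi_{g,S}$-module of marked trivalent graphs modulo the IHX relation.

\begin{thm}\label{thm:group}
The homology of $\MGC_{g,S}$ is concentrated in defect $0$, and $J_{g,S}$ is a free abelian group. Consequently, for every $\Q\Pi_{g,S}$-module $V$ and all $i$,
\[
H_i\left(\MGC_{g,S}\otimes_{\Pi_{g,S}}V\right)\cong H_i\left(\Pi_{g,S};J_{g,S}\otimes V\right).
\]
In particular, for $2g+|S|\geq 4$,
\[
W_0H_c^{3g-3+|S|-i}(\MM_{g,S};\Q)\cong H_i\left(\Pi_{g,S};J_{g,S}\otimes\Q\right).
\]
\end{thm}

For $S=\emptyset$ the first assertion says that the compactly supported cohomology of Culler--Vogtmann Outer space \cite{CV} vanishes below its dimension. This differs from the theorem of Bestvina and Feighn \cite{BF} on the cocompact bordification, whose compactly supported cohomology lies in degree $2g-3$. Outer space is locally a product of Euclidean space and spaces of metric trees, so the statement is also an analog of the tropical Lefschetz theorems of Adiprasito and Bj\"orner \cite{AB}. A different link between graph cohomology and groups is due to Hainaut and Petersen \cite{HP}, who find it inside the cohomology of the handlebody group.

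The proof of Theorem \ref{thm:main} pushes down the highest peak of the flow. This strategy is borrowed from \cite{CV} and from the complexes of cycles on surfaces of Bestvina--Bux--Margalit \cite{BBM} and Hatcher \cite{Hcyc}. The laminar condition is modelled on the usual normal form for operations on Lie bialgebras, in which all cobrackets precede all brackets \cite{EE}.

Next we turn to the location of the cohomology. Let $b_i(g,n)$ be the $\ell^2$-Betti number of $\MGC_{g,S}$ in defect $i$, where $n=|S|$. By Theorem \ref{thm:group} it is an invariant of the module $J_{g,S}$. The alternating sum is the orbifold Euler characteristic known from \cite{K,CFGP},
\begin{equation}\label{equ:chi}
\sum_i(-1)^ib_i(g,n)=(g+n-2)!\,\frac{B_g}{g!},\qquad \frac{x}{1-e^{-x}}=\sum_{g\geq0}B_g\frac{x^g}{g!}.
\end{equation}
It vanishes for odd $g\geq3$ and has the sign $(-1)^{g/2-1}$ for even $g\geq 2$. A closed hyperbolic manifold of dimension $g-2$ has the same sign pattern, which suggests the following.

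\begin{conjecture}\label{conj}
For $g\geq2$ one has $b_i(g,n)=0$ unless $i=g/2-1$.
\end{conjecture}

Heuristically, this places most of $W_0H_c(\MM_g)$ near the degree $5g/2$. We are not able to prove the conjecture, and we prove nothing about the distribution of the ordinary Betti numbers. We do show that vanishing in odd loop orders forces the conjectured degree in even loop orders. A \emph{lollipop} is a trivalent vertex carrying a tadpole. Let $\MGC^\circ_{g,S}$ be the quotient of $\MGC_{g,S}$ by the graphs with a lollipop, and let $b_i^\circ(g,n)$ be its $\ell^2$-Betti numbers.

\begin{thm}\label{thm:parity}
Let $g\geq2$ be even. Assume that $b_i(h,m)=b_i^\circ(h,m)=0$ for all odd $h$ with $3\leq h\leq g+1$, all $m\geq0$ and all $i$. Then for every $n\geq1$
\[
b_i(g,n)=\begin{cases}(g+n-2)!\,|B_g|/g! &\text{for } i=g/2-1,\\ 0&\text{otherwise.}\end{cases}
\]
\end{thm}

Theorems \ref{thm:main} and \ref{thm:group} are unconditional. The hypothesis of Theorem \ref{thm:parity} remains open.

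\subsection*{Outline of the paper}
Section \ref{sec:prelim} fixes conventions, and Section \ref{sec:complexes} introduces the graph complexes. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and Theorem \ref{thm:group} in Section \ref{sec:group}. Section \ref{sec:picture} treats the $\ell^2$-Betti numbers.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We always assume $2g-2+|S|>0$. A graph of type $(g,S)$ is a finite connected graph of loop order $g$ with hairs labelled bijectively by $S$. All vertices have valence at least three, counting hairs. Tadpoles and multiple edges are allowed. Hairs count as half-edges but not as edges. A graph of defect $i$ then has $3g-3+|S|-i$ edges. We write $(g,n)$ for $(g,\{1,\dots,n\})$.

Fix a graph $X$ of type $(g,S)$ and identify $S$ with the set of ends of its hairs. A marking of $\Gamma$ is a homotopy equivalence $X\to\Gamma$ that is the identity on $S$, up to homotopy relative to $S$. A marked graph has no nontrivial automorphisms. Markings are transported along contractions of non-tadpole edges. The group $\Pi_{g,S}$ of markings of $X$ itself is the group denoted $\Gamma_{g,|S|}$ in \cite{CHKV}. It acts on the set of marked graphs with finitely many orbits, and the stabilizers are the finite groups $\Aut(\Gamma)$.

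\subsection{Sphere systems}\label{sec:spheres}
We recall the standard dictionary of \cite{Hat,HV}. Let $M_{g,S}$ be the connected sum of $g$ copies of $S^1\times S^2$, with one open ball removed for each element of $S$. A sphere system is an isotopy class of collections of disjoint, pairwise non-parallel spheres, none of which bounds a ball or is parallel to the boundary. Passing to the dual graph identifies the systems with simply connected complementary pieces with the marked graphs. Deleting a sphere corresponds to contracting an edge.

Suppose that a system $\sigma$ cuts $M_{g,S}$ into pieces $M_{g_j,S_j}$. Then the marked graphs containing $\sigma$ correspond bijectively to tuples of marked graphs of the types $(g_j,S_j)$, by cutting the edges of $\sigma$ into pairs of hairs. The image of $\prod_j\Pi_{g_j,S_j}$ has finite index in the stabilizer of $\sigma$. The kernel of this homomorphism fixes a tuple of marked graphs and is therefore finite.

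\subsection{$\ell^2$-Betti numbers}\label{sec:l2}
Let $G$ be a group and $C$ a bounded complex of $\Z G$-modules such that $C\otimes\Q$ is finitely generated and projective. We write $b_i(C)$ for the von Neumann dimension of $H_i(C\otimes_G\mathcal N(G))$, and call $C$ \emph{$\ell^2$-acyclic} if all $b_i(C)$ vanish. We use the following facts from \cite[Chapter 6]{L}.
\begin{itemize}
\item The dimension is additive in exact sequences, and $b_i$ is invariant under equivariant quasi-isomorphisms.
\item Induction to a larger group preserves $b_i$. Restriction to a subgroup of finite index and pullback along a surjection with finite kernel multiply it by a positive constant.
\item For $r\geq1$ a finite free resolution of $\Z$ over the group $\Z^r$ is $\ell^2$-acyclic.
\end{itemize}

\section{Graph complexes}\label{sec:complexes}

\subsection{The complex of marked graphs}
An orientation of a graph is an ordering of its edges up to even permutations. The group $\MGC_{g,S}$ is spanned over $\Z$ by the oriented marked graphs, where reversing the orientation changes the sign. The differential $\delta$ is the sum over all ways of splitting one vertex into two, with the new edge placed first in the ordering. Thus $\Gamma$ occurs in $\delta\Gamma'$ exactly when $\Gamma'=\Gamma/e$ for an edge $e$. This is the compactly supported cellular cochain complex of the space of marked metric graphs, whose cells are the open orthants of edge lengths.

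Taking coinvariants forgets the markings. Up to regrading, $\MGC_{g,S}\otimes_{\Pi_{g,S}}\Q$ is the $g$-loop part of the hairy graph complex $\HGC_0^S$ of \cite{AWZ}. By \cite{CGP1,CGP2}, in the form of \cite[Theorem 1]{AWZ}, one has for $2g+|S|\geq4$
\begin{equation}\label{equ:CGP}
H_i\left(\MGC_{g,S}\otimes_{\Pi_{g,S}}\Q\right)\cong W_0H_c^{3g-3+|S|-i}(\MM_{g,S};\Q).
\end{equation}
The coefficients $\det H_1(X;\Q)$ give the odd graph complex instead, see \cite{CoV}.

\subsection{Trees and wheels}\label{sec:wheels}
For $g=0$ the markings carry no information. The space of trees with $n$ leaves is a wedge of $(n-2)!$ spheres of top dimension \cite{V}. Hence the homology of $\MGC_{0,n}$ is free of rank $(n-2)!$ and lies in defect $0$.

For a nonempty set $T$ let $\W_T$ be the quotient of $\MGC_{1,T}$ by the graphs having an edge outside the cycle. It is spanned by the marked \emph{wheels}.

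\begin{lemma}\label{lem:wheel}
The homology of $\W_T$ is $\Z$, in defect $0$. If $|T|\geq2$ then $\W_T$ is $\ell^2$-acyclic.
\end{lemma}
\begin{proof}
The marking orients the circle. It also singles out lifts of the feet of the hairs to the universal cover, up to a common deck transformation. A marked metric wheel is thus the same as a total length together with a point of $\R^T/\R(1,\dots,1)$. So $\W_T$ computes the compactly supported cohomology of $\R_{>0}\times\R^{|T|-1}$, whose top cells are the trivalent wheels. The group $\Pi_{1,T}$ contains the translation lattice $\Z^{|T|-1}$ with index two, and over this lattice $\W_T$ is a finite free resolution of $\Z$.
\end{proof}

\subsection{Flows and bottlenecks}
Fix $p\in H_1(X,S;\Z)$. On a marked graph, $p$ is represented by a unique relative cellular cycle. We call an edge or hair \emph{null} if its coefficient is zero. We direct the others so that their coefficients are positive, and call their union the \emph{support}. The half-edges at a vertex $v$ are then incoming, outgoing or null. The \emph{load} $\lambda(v)$ is the total incoming flow, which equals the total outgoing flow. The vertex is \emph{merging} if it has at least two incoming half-edges, and \emph{forking} if it has at least two outgoing ones.

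\begin{defi}
A \emph{bottleneck} is a directed path $v_0\to\dots\to v_k$, with $k\geq0$, such that
\begin{itemize}
\item $v_0$ is merging and $v_k$ is forking;
\item $v_j$ is not merging for $j>0$, and not forking for $j<k$.
\end{itemize}
\end{defi}

All vertices of a bottleneck have the same load, which we call the load of the bottleneck. From any of its vertices one recovers the bottleneck by walking backwards to the first merging vertex and forwards to the first forking vertex. Hence its vertices are distinct, and different bottlenecks are disjoint. A shortest directed path from a merging to a forking vertex is a bottleneck. So a graph is laminar if and only if it has no bottleneck.

\begin{lemma}\label{lem:circles}
In a laminar graph every simple directed cycle is a connected component of the support. If all hairs are null, the support is a disjoint union of circles.
\end{lemma}
\begin{proof}
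The flow entering a simple directed cycle equals the flow leaving it. Hence the cycle contains a merging vertex if and only if it contains a forking vertex. In a laminar graph it cannot contain both, so it contains neither. If all hairs are null, then every component of the support contains a directed cycle.
\end{proof}

\section{The relation of laminar and marked graph complexes}\label{sec:main}

\subsection{Contracting an edge}

\begin{lemma}\label{lem:mono}
Let $B$ be a bottleneck of load $\lambda$ in $\Gamma$, and let $e$ be an edge that is not a tadpole.
\begin{enumerate}
\item If $e$ belongs to $B$, then contracting $e$ gives a load preserving bijection between the bottlenecks of $\Gamma$ and those of $\Gamma/e$.
\item In general, either the image of $B$ is a bottleneck of load $\lambda$ in $\Gamma/e$, or $\Gamma/e$ has a bottleneck of load greater than $\lambda$.
\end{enumerate}
\end{lemma}
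\begin{proof}
In case (1) the path $B$ is shortened and no other vertex changes. The claim follows because bottlenecks are disjoint.

For (2) we may assume that $e$ is not in $B$, but joins a vertex $v$ of $B$ to some vertex $w$. Let $c\geq0$ be the flow through $e$. If $c>0$, then $e$ is one of several incoming edges at the first vertex of $B$, or one of several outgoing edges at the last. So in all cases $c<\lambda$, and $v$ has both an incoming and an outgoing half-edge other than $e$. The vertex $u$ obtained by contracting $e$ has load $\lambda+\lambda(w)-c$.

If $\lambda(w)>c$, then $w$ also has an incoming and an outgoing half-edge other than $e$. Thus $u$ is both merging and forking, so it is a bottleneck of load greater than $\lambda$.

If $\lambda(w)=c$, then $w$ is not on $B$. The contraction replaces the half-edge of $e$ at $v$ by some null half-edges and, if $c>0$, by one or more half-edges of the same direction as $e$. The image of $B$ is therefore a bottleneck of load $\lambda$.
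\end{proof}

In particular, if $\Gamma/e$ is laminar then so is $\Gamma$. This shows that $\LGC^p_{g,S}$ is a subcomplex.

\subsection{The proof of Theorem \ref{thm:main}}
We show that the quotient $Q=\MGC_{g,S}/\LGC^p_{g,S}$ is acyclic. It is spanned by the graphs with at least one bottleneck. For such a graph let $\Lambda(\Gamma)$ be the largest load of a bottleneck. Call an edge \emph{heavy} if it belongs to a bottleneck of load $\Lambda(\Gamma)$, and \emph{light} otherwise.

By Lemma \ref{lem:mono} the differential does not increase $\Lambda$. Since $\Lambda$ is a positive integer and our chains are finite, the filtration of $Q$ by $\Lambda$ is bounded below and exhaustive. It suffices to treat each graded piece.

Suppose then that $\Lambda(\Gamma/e)=\Lambda(\Gamma)$. By Lemma \ref{lem:mono}(2) every heavy edge other than $e$ stays heavy in $\Gamma/e$. So if $e$ is light, then $\Gamma/e$ has fewer light edges than $\Gamma$. If $e$ is heavy, the number of light edges is unchanged, by Lemma \ref{lem:mono}(1). We may therefore filter a second time, by the number of light edges. This filtration is finite, and the differential on the associated graded consists of the splittings that create a heavy edge.

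The associated graded complex is a direct sum of subcomplexes, indexed by the marked graph $\bar\Gamma$ obtained from $\Gamma$ by contracting all heavy edges. In $\bar\Gamma$ each bottleneck of maximal load is a single vertex, and there is at least one. Let $v$ be such a vertex and let $N_v$ be its set of null half-edges.

To expand $v$ into a bottleneck $v_0\to\dots\to v_k$, one has to attach all incoming half-edges to $v_0$ and all outgoing ones to $v_k$. It only remains to distribute $N_v$. Let $A_j\subset N_v$ be the set of half-edges attached to $v_0,\dots,v_{j-1}$. The vertices $v_0$ and $v_k$ are automatically at least trivalent, while each intermediate vertex needs a null half-edge. Thus the expansions of $v$ correspond to the chains
\[
\emptyset\subseteq A_1\subsetneq A_2\subsetneq\dots\subsetneq A_k\subseteq N_v,\qquad k\geq0.
\]
Different choices give different marked graphs, because $\bar\Gamma$ has no marked automorphisms. The differential inserts one further set into a chain. Hence the summand of $\bar\Gamma$ is the tensor product, over the vertices $v$, of the augmented cochain complexes of the posets of all subsets of $N_v$. Each of these posets has a least element and is contractible, also when $N_v$ is empty. So the summand is acyclic. \hfill\qed

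\section{Graph cohomology as group homology}\label{sec:group}

\subsection{The proof of Theorem \ref{thm:group}}
We prove the first assertion by induction on $g$, for all $S$ at once. The case $g=0$ was recalled in Section \ref{sec:wheels}.

For $g\geq1$ choose a nonzero class $p\in H_1(X;\Z)$, so that all hairs are null. By Theorem \ref{thm:main} we may replace $\MGC_{g,S}$ by $\LGC^p_{g,S}$. By Lemma \ref{lem:circles} the support of a laminar graph $\Gamma$ is a nonempty disjoint union of circles. Let $m(\Gamma)$ be the number of null half-edges attached to these circles, and let $\sigma(\Gamma)$ be the sphere system formed by the null edges with at least one end on them.

There are three kinds of terms in $\delta\Gamma$.
\begin{itemize}
\item A vertex outside the circles is split.
\item A vertex on a circle is split, and the new edge lies in the circle.
\item A vertex on a circle is split, and the new edge is null.
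\end{itemize}
The first two preserve $m$ and $\sigma$. The third replaces at least two null half-edges by one, and so decreases $m$. Thus $m$ defines a finite filtration whose associated graded is a direct sum over sphere systems $\sigma$.

Fix a system $\sigma$ that occurs, and cut along it as in Section \ref{sec:spheres}. The class $p$ is uniquely a sum of classes on the pieces. The pieces on which it is nonzero have loop order one and carry an arbitrary marked wheel. The other pieces have loop orders $g_j<g$ and carry an arbitrary marked graph. The summand of $\sigma$ is therefore
\[
\bigotimes_k\W_{T_k}\otimes\bigotimes_j\MGC_{g_j,S_j}.
\]
By Lemma \ref{lem:wheel}, the induction hypothesis and the K\"unneth formula, its homology is free and lies in defect $0$. Hence the homology of $\LGC^p_{g,S}$ lies in defect $0$. It is a finite iterated extension of free abelian groups, so it is free. This completes the induction.

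Now $\MGC_{g,S}\otimes V$, with the diagonal action, is a resolution of $J_{g,S}\otimes V$. Its terms are sums of modules induced from rational representations of the finite groups $\Aut(\Gamma)$, and so have no higher group homology. Its coinvariants therefore compute $H_\bullet(\Pi_{g,S};J_{g,S}\otimes V)$. The last assertion follows from \eqref{equ:CGP}. \hfill\qed

\subsection{Link diagrams}
Let $\gamma$ be a finite set of conjugacy classes in $F_g$, each with a positive integer multiplicity. Consider the marked graphs in which these classes are represented by disjoint embedded circles. They span a subcomplex of $\MGC_{g,S}$, whose homology in defect $0$ we denote by $J^\gamma$. This is a group of marked Jacobi diagrams on a link, in which the relations along the circles are the STU relations.

\begin{cor}
For every nonzero $p\in H_1(X;\Z)$ the natural map $\bigoplus_\gamma J^\gamma\to J_{g,S}$ is an isomorphism, where the sum is over all $\gamma$ with total homology class $p$.
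\end{cor}
\begin{proof}
By Lemma \ref{lem:circles}, the complex $\LGC^p_{g,S}$ is the direct sum of the subcomplexes belonging to these $\gamma$. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{The (conjectural) location of the cohomology}\label{sec:picture}

\subsection{Removing the vertex at a hair}
Fix $a\in S$, and let $v$ be the vertex carrying the hair $a$. Call a graph \emph{rooted} if it stays connected, as a topological space, when $v$ and this hair are removed. The rooted graphs span a subcomplex. The next lemma is a marked version of the cut vertex arguments of \cite{CGV,W}.

\begin{lemma}\label{lem:root}
For $g\geq1$ the inclusion of the rooted graphs into $\MGC_{g,S}$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Filter the quotient by the number of edges that are not bridges. On the associated graded the differential only creates bridges.

Group the other edges into \emph{blocks}, two edges being in the same block if they lie on a common simple cycle. Call a block \emph{near} if it can be reached from $v$ along a possibly empty path of bridges, and call the end of that path its \emph{root}. There is a near block, since $g\geq1$. Contracting a bridge changes neither the set of blocks nor the set of near blocks. A \emph{stem} is an edge that provides the only half-edge at the root of a near block not belonging to that block. A graph is rooted exactly when the hair $a$ plays this role, and then it has no stems.

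Contracting a bridge $e$ preserves all stems other than $e$, since no second bridge meets their roots. It creates no stems, since all valences are at least three. So we may filter again, by the number of edges that are not stems, and the remaining differential creates stems.

Consider a graph that is not rooted and has no stems. Each near block has at least two other half-edges at its root. It can thus be pulled off onto a stem in exactly one way, independently of the other near blocks. Hence the associated graded is a sum of nonempty tensor products of complexes $\Z\xrightarrow{\cong}\Z$, and is acyclic.
\end{proof}

In the rest of this section each graded piece of a filtration is induced from the stabilizer of a sphere system, or is a finite sum of such complexes. All pieces of the sphere system except at most one have a finite group. By Sections \ref{sec:spheres} and \ref{sec:l2}, the vanishing of the $\ell^2$-Betti numbers can then be read off from the remaining piece.

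Suppose that $g,n\geq1$ and $(g,n)\neq(1,1)$. Filter the rooted graphs by the number $s\geq2$ of edges at $v$, and cut these edges. This leaves the vertex $v$, of defect $s-2$, and an arbitrary graph of type $(g-s+1,n-1+s)$. Lemma \ref{lem:root} thus gives
\begin{equation}\label{equ:rec}
b_i(g,n)\neq0\quad\Longrightarrow\quad b_{i-s+2}(g-s+1,n-1+s)\neq0\ \text{ for some }2\leq s\leq g+1.
\end{equation}
Write $\chi(g,n)$ for the left-hand side of \eqref{equ:chi}. It is the signed count of graphs with weights $1/|\Aut\Gamma|$, so we also obtain
\[
\chi(g,n)=\sum_{s=2}^{g+1}\frac{(-1)^s}{s!}\,\chi(g-s+1,n-1+s).
\]
Together with $\chi(0,n)=(n-2)!$ and $\chi(1,1)=\frac12$, this recovers \eqref{equ:chi} for $n\geq1$.

\subsection{The filtration by lollipops}
Let $F^s\subset\MGC_{h,m}$ be the subcomplex of graphs with at least $s$ lollipops. Assume that $h\geq2$ and $(h,m)\neq(2,0)$. Cutting off the lollipops shows that for $0\leq s\leq h$
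\begin{equation}\label{equ:lolli}
b_i(F^s/F^{s+1})\neq0\quad\Longleftrightarrow\quad b_i^\circ(h-s,m+s)\neq0 .
\end{equation}

\begin{lemma}\label{lem:one}
The complex $\MGC^\circ_{1,n}$ is $\ell^2$-acyclic for all $n\geq1$.
\end{lemma}
\begin{proof}
Filter by the number $m$ of half-edges attached to the cycle and not belonging to it, as in Section \ref{sec:group}. Without lollipops we have $m\geq2$. Each graded piece is a finite sum of complexes induced from a tensor product of $\W_T$, with $|T|=m$, and complexes of trees. Now use Lemma \ref{lem:wheel}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:parity}}
We bound the defect from both sides.

\emph{Step 1. For even $2\leq h\leq g$ and $n\geq1$, one has $b_i(h,n)=0$ if $i<h/2-1$.}
We use induction on $h$. If $b_i(h,n)\neq0$, then \eqref{equ:rec} provides $h'<h$ and $n'\geq1$ with $b_{i'}(h',n')\neq0$ and $i=i'+h-h'-1$. If $h'\leq1$, then $i\geq h-2\geq h/2-1$. Otherwise the hypothesis forces $h'$ to be even, so that $h'\leq h-2$. By induction,
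\[
i\geq(h'/2-1)+h-h'-1\geq h/2-1.
\]

\emph{Step 2. For even $0\leq h\leq g$ and $n\geq1$, one has $b^\circ_i(h,n)=0$ if $i>h/2$.}
This is clear for $h=0$. For $h\geq2$ consider the filtration $F^\bullet$ of $\MGC_{h+1,n-1}$. By hypothesis $F^0$ and $F^0/F^1$ are $\ell^2$-acyclic. Hence so is $F^1$, and
\[
b_i(F^1/F^2)=b_{i-1}(F^2).
\]
The graded pieces of $F^2$ correspond under \eqref{equ:lolli} to loop orders at most $h-1$. Those of odd loop order are $\ell^2$-acyclic, by the hypothesis and Lemma \ref{lem:one}. By induction, the others contribute only in defects at most $h/2-1$. So $b_i(F^1/F^2)=0$ for $i>h/2$, and the claim follows from \eqref{equ:lolli} with $s=1$.

\emph{Step 3. For $n\geq1$ one has $b_i(g,n)=0$ if $i>g/2-1$.}
Let $D$ be the complex of marked graphs of type $(g+1,n-1)$ with one distinguished lollipop. Cutting off this lollipop shows that $b_i(D)$ is a positive multiple of $b_i(g,n)$. Forgetting which lollipop is distinguished gives equivariant maps of complexes
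\[
D\to F^1\to F^1/F^2 ,
\]
where $F^\bullet$ is the filtration of $\MGC_{g+1,n-1}$. The composition is surjective. Its kernel $K$ is spanned by the graphs with a further lollipop. As in Step 2, $F^1$ is $\ell^2$-acyclic. So the composition induces a map on $\ell^2$-homology whose image has dimension zero, and the long exact sequence gives $b_i(D)\leq b_i(K)$.

Filter $K$ by the number $s\geq1$ of further lollipops. The $\ell^2$-Betti numbers of the graded pieces are positive multiples of $b_i^\circ(g-s,n+s)$. These vanish for odd $s$. For even $s\geq2$ they vanish if $i>g/2-1$, by Step 2. This proves the claim.

By Steps 1 and 3 only $b_{g/2-1}(g,n)$ can be nonzero, and its value is given by \eqref{equ:chi}. \hfill\qed

\begin{rem}
For $(g,n)=(2,0)$ Conjecture \ref{conj} can be checked by hand. Each marked rose splits into exactly one marked dumbbell, and each dumbbell arises from exactly one rose. These graphs cancel. What is left are the theta graphs, in defect $0$, which contribute $1/12=B_2/2$.
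\end{rem}

\end{document}
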